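\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Claim}[Theorem]{Claim}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\FI}{FI}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}

\title{Testing Intersections of Halfspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

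\begin{abstract}
An intersection of $k$ halfspaces is a convex polyhedron with at most $k$ facets. We give an algorithm that uses membership queries to test whether a subset of $\R^n$ is such an intersection, or is $\eps$-far from all of them under the Gaussian measure. It makes $\poly(\log k,1/\eps)$ queries, whatever the dimension, and the parameter $k$ is the same in both cases. The best previous dimension-free bound was $k^{\poly(\log k/\eps)}$~\cite{DMN21}. We also show that testers with one-sided error need more than $k$ queries, and that no tester can avoid a dependence on $k$ altogether.
\end{abstract}

\section{Introduction}

Can the decisions of a black-box classifier on $\R^n$ be reproduced by a list of $k$ linear requirements, all of which must be met? An auditor who can submit applications to a screening system may want to know this without paying to reconstruct the system. Let $\gamma$ be the standard Gaussian measure on $\R^n$, and let $\dist(f,f')=\gamma\{f\ne f'\}$. Let $\cH_k$ be the class of indicators of intersections of at most $k$ closed halfspaces, together with the two constant functions. We study the following problem.

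\medskip\noindent{\sc PolytopeTesting:} Given $k\ge1$, $\eps\in(0,1)$ and query access to a Borel function $f:\R^n\to\{0,1\}$, accept if $f\in\cH_k$ and reject if $\dist(f,\cH_k)>\eps$, in each case with probability at least $2/3$.

\medskip
Intersections of halfspaces are a standard benchmark in learning theory. They are therefore a natural place to ask how much cheaper testing can be than learning~\cite{GGR98}. For $k=1$, Matulef, O'Donnell, Rubinfeld and Servedio~\cite{MORS10} showed that $\poly(1/\eps)$ queries suffice. Their tester relies on an extremal property of halfspaces that has no known counterpart for larger $k$.

One can always test by learning a hypothesis and examining it, for instance with the algorithm of~\cite{KOS08}. The cost then grows with $n$. De, Mossel and Neeman removed this dependence by learning $f$ only up to a rotation, inside an implicitly represented subspace that contains the $k$ normals. Their first tester~\cite{DMN19} makes a number of queries exponential in $k$, and their second~\cite{DMN21} makes $k^{\poly(\log k/\eps)}$. To our knowledge the latter is the best known dimension-free bound.

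Both testers end up with a description of the whole polytope, and such a description has to account for every facet that matters. Must a tester pay for the facets one by one? We prove that exponentially fewer queries are enough.

\begin{Theorem}\label{thm:main}
There is an algorithm, {\tt Testing Polytopes}, that solves {\sc PolytopeTesting} for all $n,k,\eps$ with
\[
\left(\frac{\log 2k}{\eps}\right)^{O(1)}
\]
queries. It runs in time $n\cdot(\log(2k)/\eps)^{O(1)}$, counting real arithmetic and the sampling of a Gaussian as unit operations.
\end{Theorem}

\noindent We prove Theorem~\ref{thm:main} in Section~\ref{sec:main}. The algorithm is adaptive and has two-sided error. In Section~\ref{sec:lower} we show that two-sided error is essential, and that the dependence on $k$ cannot be removed.

\begin{Theorem}\label{thm:lower}
(a) Let $\eps\le1/3$ and let $n$ be large in terms of $k$. An algorithm for {\sc PolytopeTesting} that accepts every $f\in\cH_k$ with probability $1$ makes more than $k$ queries.

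(b) There is a constant $\eps>0$ such that, for large $k$ and a suitable $n$, every algorithm for {\sc PolytopeTesting} makes $\Omega(\log\log k)$ queries, and every non-adaptive one makes $\Omega(\log^{1/5}k)$.
\end{Theorem}

\noindent We do not determine the optimal dependence on $k$ between $\log\log k$ and $\poly(\log k)$. Our parameters are chosen to make the proof easy to check, and the resulting exponent in Theorem~\ref{thm:main} is very large (about $15000$). Also, the tester of~\cite{DMN21} is non-adaptive and noise tolerant, while ours is neither.

\subsection{Related work and our approach}

Two nearby problems have been studied in Gaussian space.

\medskip\noindent{\sc SurfaceAreaTesting:} Decide whether a set has small Gaussian surface area or is far from all sets of comparable surface area.

\medskip\noindent{\sc ConvexityTesting:} Decide whether a set is convex or $\eps$-far from every convex set.

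\medskip
The first has dimension-free testers~\cite{KNOW14,Neeman14}, and members of $\cH_k$ have surface area $O(\sqrt{\log 2k})$ by a theorem of Nazarov (see~\cite{KOS08}). Surface area does not count facets, however. A ball of radius $\sqrt n$ has constant surface area, and is far from $\cH_k$ for large $n$. For the second problem, Chen, De, Nadimpalli, Servedio and Waingarten~\cite{CDNSW24} proved lower bounds that grow with $n$. Part (b) of Theorem~\ref{thm:lower} is a reduction from one of them.

\paragraph{Our Approach.}
Fix a point of the set. Binary search along rays from this point gives access to a real function $h$. If $f\in\cH_k$, then $h$ is essentially the maximum of zero and $k$ affine functions. Space then splits into convex \emph{cells}, on each of which $h$ is affine, and
\[
\text{number of cells}=\E_{x\sim\gamma}\left[\frac1{\gamma(\text{cell of }x)}\right].
\]
This is the identity used in~\cite{CRT05} to count the connected components of a graph. A cell may have measure about $1/k$, so we cannot afford to find it by sampling. Instead we learn the one affine function that is active at $x$, and use it to guide a random walk that measures the cell.

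The difficulty is soundness, since an arbitrary $f$ has no cells and the walk need not mix. We use two main tests.
\begin{itemize}
\item \textbf{Counting.} We measure cells by annealed importance sampling~\cite{Jarzynski97,Neal01}, which is unbiased whether or not the walk mixes. Hence, for any $h$, it is unlikely to overestimate the measure of the set of points where $h$ has nearly the same slope as at $x$. If the test passes, the gradient of a smoothed version of $h$ stays close to a set of about $k$ vectors.
\item \textbf{Curvature.} We check that the Hessian of a smoothed version of $h$ is nearly positive semidefinite at random points. For this we use a Gaussian bilinear sketch, as in~\cite{NSW22}. We then prove that the negative part of the Hessian bounds the distance to the convex functions, with no loss in the dimension. This is a second-order analogue of the directed isoperimetric inequalities of monotonicity testing~\cite{KMS18,FP24}; the second of these papers also argues through a flow and optimal transport.
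\end{itemize}
A stability theorem for optimal transport potentials~\cite{Ruan26,LM26} joins the two conclusions. A convex function whose gradient is close to taking $k$ values is close to a maximum of $k$ affine functions.

As in~\cite{DMN19}, no gradient is ever computed. We only compare slopes along random directions, and this keeps $n$ out of the query complexity.

\section{Preliminaries}

Unless stated otherwise, random points are independent samples from $\gamma$, and $\|\cdot\|_p$ is the $L^p$ norm. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|_F$ for the Frobenius norm. A symmetric matrix splits as $A=A_+-A_-$, with $A_\pm\succeq0$ and $A_+A_-=0$. The letter $C$ denotes absolute constants.

\begin{Definition}
For $t>0$, put $\rho=e^{-t}$ and $\sigma=\sqrt{1-\rho^2}$. The \emph{Ornstein--Uhlenbeck operator} is $P_tu(x)=\E_z\,u(\rho x+\sigma z)$.
\end{Definition}

The operator $P_t$ preserves convexity and multiplies the Hermite component of degree $j$ by $e^{-jt}$. It follows that
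\begin{equation}\label{eq:ou}
\|u-P_tu\|_2^2\le\|u\|_2^2-\|P_tu\|_2^2,\qquad \|\nabla P_tu\|_2\le\|u\|_2/\sqrt{2t}.
\end{equation}
Gaussian integration by parts gives
\begin{equation}\label{eq:der}
\nabla P_tu(x)=\frac\rho\sigma\,\E_z[u(\rho x+\sigma z)\,z],\qquad
\nabla^2P_tu(x)=\frac{\rho^2}{\sigma^2}\,\E_z[u(\rho x+\sigma z)(zz^\top-I)].
\end{equation}

We use three standard facts (see~\cite{BGL14,Villani03}).
\begin{itemize}
\item A $\kappa$-strongly log-concave probability measure satisfies the Poincar\'e inequality $\Var u\le\kappa^{-1}\E|\nabla u|^2$. In particular, its covariance is at most $\kappa^{-1}I$.
\item If $u$ is $L$-Lipschitz, then $\E e^{q(u-\E u)}\le e^{q^2L^2/2}$ under $\gamma$.
\item A log-concave measure $\pi$ satisfies $\pi((1-\kappa)E'+\kappa E)\ge\pi(E')^{1-\kappa}\pi(E)^\kappa$ for convex sets $E,E'$ and $\kappa\in(0,1)$.
\end{itemize}

\begin{Lemma}[Nazarov; see~\cite{KOS08,CCK17}]\label{lem:naz}
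For unit vectors $a_1,\dots,a_k$, reals $c_1,\dots,c_k$ and $\delta>0$,
\[
\gamma\{\ip{a_j}x\le c_j+\delta\ \ \forall j\}-\gamma\{\ip{a_j}x\le c_j\ \ \forall j\}\le\delta\,(\sqrt{2\log k}+2).
\]
\end{Lemma}

The remaining tools come from optimal transport. All measures in them are probability measures on $\R^n$ with finite second moment, and $W_2$ is the quadratic Wasserstein distance. For a measure with density $\nu$, let $\Ent(\nu)=\int\nu\log\nu$ and $\FI(\nu)=\int|\nabla\log\nu|^2\,d\nu$.

\begin{Definition}
The \emph{Brenier potential} $\varphi_\nu$ is the unique convex function with $\E\varphi_\nu=0$ such that $\nabla\varphi_\nu(x)\sim\nu$ when $x\sim\gamma$.
\end{Definition}

\begin{Lemma}[\cite{Ruan26}; see also~\cite{LM26}]\label{lem:stab}
For all $\mu$ and $\nu$, we have $\|\varphi_\mu-\varphi_\nu\|_2\le W_2(\mu,\nu)$.
\end{Lemma}

\begin{Lemma}[\cite{Caffarelli00,CEF19}, {\cite[Theorem 3.1]{Kolesnikov10}}]\label{lem:caff}
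Let $\nu$ have density $e^{-W}$, where $W$ is smooth and $\nabla^2W\preceq I/s$. Then $\varphi_\nu$ is smooth, $\nabla^2\varphi_\nu\succeq\sqrt s\,I$, and $\E\|(\nabla^2\varphi_\nu)^{-1}\|_F^2\le\FI(\nu)$.
\end{Lemma}

\noindent These are Caffarelli's regularity and contraction theorems and Kolesnikov's Sobolev estimate. They are applied to the inverse of $\nabla\varphi_\nu$, which is the optimal map from $\nu$ to $\gamma$. The hypothesis holds for every measure of the form $\mu*N(0,sI)$.

\begin{Lemma}[see~\cite{Barron86,OV00}]\label{lem:heat}
Suppose $\Ent(\mu)$ is finite. Let $\nu=\mu*N(0,sI)$ and $D=\Ent(\mu)-\Ent(\nu)$. Then $\FI(\nu)\le2D/s$ and $W_2(\mu,\nu)^2\le sD/2$.
\end{Lemma}

\noindent Indeed, let $\mu_r=\mu*N(0,rI)$. De Bruijn's identity says that $D=\frac12\int_0^s\FI(\mu_r)\,dr$, and the integrand is non-increasing. Moreover $\mu_r$ moves with velocity $-\frac12\nabla\log\mu_r$, so $W_2(\mu,\nu)\le\frac12\int_0^s\FI(\mu_r)^{1/2}\,dr$.

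\section{Testing Polytopes}\label{sec:main}

Let $M=\lceil C_0\log(2k)/\eps\rceil$, where $C_0$ is an absolute constant that is large compared to all others. In particular $k+1\le e^{M/C_0}$, and we use freely that $M$ is large. We set
\[
\theta=M^{-3},\quad\eta=M^{-7},\quad\tau=M^{-11},\quad p_0=M^{-20}/k,\quad\zeta=M^{-46},\quad\sigma=M^{-76},\quad\beta=M^{76}.
\]
From now on $\rho$ and $t$ are given by $\rho=e^{-t}=\sqrt{1-\sigma^2}$. The tester is Algorithm~1.

\begin{center}
\fbox{\begin{minipage}{0.93\textwidth}
\textbf{Algorithm 1:} {\tt Testing Polytopes}
\begin{enumerate}
\item Query $f$ at $M$ random points. If all answers are $0$, accept. Otherwise let $x_0$ be the first point with $f(x_0)=1$.
\item Define $h:\R^n\to[0,3M]$, to be evaluated on demand, as follows. Start with the interval $[0,3M]$ and halve it $20M$ times. At midpoint $r$, keep the lower half if $f(x_0+\theta(x-x_0)/r)=1$, and the upper half otherwise. Let $h(x)$ be the final left endpoint.
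\item {\tt Margin Test.} Draw $M$ points $x$. Reject unless each satisfies
\begin{equation}\label{eq:margin}
\big(f(x)=1\text{ and }h(x)\le\theta-\eta\big)\quad\text{or}\quad\big(f(x)=0\text{ and }h(x)\ge\theta+\eta\big).
\end{equation}
\item Run the {\tt Slope Test}, {\tt Curvature Test} and {\tt Counting Test} on $h$ (Sections~\ref{sec:slope}--\ref{sec:count}). Accept if none of them rejects, and reject otherwise.
\end{enumerate}
\end{minipage}}
\end{center}

For every $f$ and $x_0$, the function $h$ is a fixed Borel function, and one value of it costs $20M$ queries.

\subsection{From sets to functions}

\begin{Definition}\label{def:poly}
We call $h$ \emph{polyhedral} if $|h-\min(g,3M)|\le e^{-10M}$ everywhere for some function
\[
g=\max_j\ell_j,\qquad\ell_j(x)=\ip{w_j}{x-x_0}.
\]
Here $w_0=0,w_1,w_2,\dots$ are at most $k+1$ distinct vectors with $|w_j|\le1$ and $|\ip{w_j}{x_0}|\le M$.
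\end{Definition}

\begin{Lemma}\label{lem:gauge}
Let $f\in\cH_k$. With probability at least $0.99$, either the algorithm accepts in line 1, or $h$ is polyhedral and the {\tt Margin Test} passes.
\end{Lemma}

\begin{proof}
Constant functions are immediate, so let $f$ be the indicator of $K=\{\ip{a_j}x\le c_j\ \forall j\}$ with unit vectors $a_j$. Put $s_j=c_j-\ip{a_j}{x_0}$. Apply Lemma~\ref{lem:naz} and a union bound over the $M$ points of line 1. Except with probability
\[
M\big(\theta(\sqrt{2\log k}+2)+2ke^{-M^2/2}\big)\le C/M,
\]
the point $x_0$, if found, has $s_j\ge\theta$ and $|\ip{a_j}{x_0}|\le M$ for all $j$.

Assume this, and let $w_j=\theta a_j/s_j$, dropping repeated vectors. For $r>0$, the point $x_0+\theta(x-x_0)/r$ lies in $K$ exactly when $g(x)\le r$. So the interval in line 2 always contains $\min(g(x),3M)$, and $h$ is polyhedral.

Since $K=\{g\le\theta\}$, condition~\eqref{eq:margin} can fail only if $|g(x)-\theta|\le2\eta$. Put $\lambda=2\eta/\theta=2M^{-4}$. Then
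\[
\{g\le\theta\pm2\eta\}=\{\ip{a_j}x\le c_j\pm\lambda s_j\ \forall j\}.
\]
If $c_j\le3M$, then $\lambda s_j\le4M\lambda$. If $c_j>3M$, then $c_j-\lambda s_j\ge M$. Use Lemma~\ref{lem:naz} for the constraints of the first kind and a tail bound for the rest. This gives $\gamma\{|g-\theta|\le2\eta\}\le CM^{-2}$, so the {\tt Margin Test} rejects with probability at most $C/M$.
\end{proof}

When $h$ is polyhedral, we work with the symmetric convex set
\[
G=\{x:|\ip{w_i-w_j}x|\le M|w_i-w_j|\text{ for all }i,j\},\qquad\gamma(G^c)\le e^{-M^2/3}.
\]
On $2G$ we have $g\le3M$, and so $|h-g|\le e^{-10M}$. Also $\|\max_j|\ip{w_j}z|\|_4\le M$. Splitting on whether $z\in G$ and using the Cauchy--Schwarz inequality on $G^c$, we get
\begin{equation}\label{eq:hg}
\|h-g\|_2\le2e^{-10M},\qquad\|(h-g)(\rho x+\sigma\,\cdot)\|_2\le2e^{-10M}\quad\text{for }x\in G.
\end{equation}

\subsection{Slope test}\label{sec:slope}

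We represent the slope of $h$ at $x$ by the mean-zero function
\[
F_x(z)=\frac{h(\rho x+\sigma z)-P_th(x)}\sigma .
\]
We add a symbol $\bot$ with $F_\bot=0$, and write $d(x,y)=\|F_x-F_y\|_2$. By~\eqref{eq:der} and Bessel's inequality,
\begin{equation}\label{eq:grad}
|\nabla P_th(x)-\nabla P_th(y)|\le d(x,y),\qquad|\nabla P_th(x)|\le d(x,\bot)\le3M/\sigma .
\end{equation}

Let $u(z)=(h(\rho x+\sigma z)-h(\rho y+\sigma z))/\sigma$, omitting the second term if $y=\bot$. Then $d(x,y)^2=\frac12\E(u(z)-u(z'))^2$ and $|u|\le3M/\sigma$. By Hoeffding's inequality, $\poly(M)$ values of $h$ yield an estimate $\hat d(x,y)$ with
\begin{equation}\label{eq:dhat}
\Pr\big[|\hat d(x,y)-d(x,y)|>\tau/4\big]\le e^{-M^2}.
\end{equation}
Each such estimate uses fresh randomness.

\medskip\noindent{\tt Slope Test:} Draw $\sigma^{-4}$ points $x$. Reject if $\hat d(x,\bot)>2$ for one of them.

\begin{Lemma}\label{lem:slope}
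A polyhedral $h$ passes with probability at least $0.99$. Any $h$ is rejected with probability at least $0.99$ unless
\begin{equation}\label{eq:S}
\gamma\{x:d(x,\bot)>3\}\le\sigma^3.
\end{equation}
\end{Lemma}

\begin{proof}
The function $g$ is $1$-Lipschitz. By the Poincar\'e inequality and~\eqref{eq:hg}, $d(x,\bot)\le1+2e^{-10M}/\sigma$ for $x\in G$. Both statements now follow from~\eqref{eq:dhat}.
\end{proof}

\subsection{Curvature test}\label{sec:curv}

Let $H=P_{t/2}h$, $\bar\rho=\sqrt\rho$ and $\bar\sigma=\sqrt{1-\rho}$, so that $\sigma^2/2\le\bar\sigma^2\le\sigma^2$. Put
\[
h_x(z)=h(\bar\rho x+\bar\sigma z),\qquad A(x)=\E_z[h_x(z)(zz^\top-I)].
\]
By~\eqref{eq:der}, $\nabla^2H=(\bar\rho/\bar\sigma)^2A$. The Hermite component of $h_x$ of degree two is $\frac12(z^\top Az-\tr A)$, so $\|A\|_F\le\sqrt2\,\|h_x\|_2\le5M$. Let $m=M^{480}$ and $\alpha=m^{-3}$.

\medskip\noindent{\tt Curvature Test:} Repeat the following round $m^5$ times. Draw $x,\xi_0,\dots,\xi_m$. For $i<j$, let $\hat S_{ij}=\hat S_{ji}$ be the average, over $m^{24}$ samples $z$, of
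\[
\frac1{4\alpha^2}\sum_{e,e'\in\{\pm1\}}ee'\,h_x\big(\alpha e\xi_i+\alpha e'\xi_j+\sqrt{1-2\alpha^2}\,z\big).
\]
Set $\hat S_{ii}=0$. Reject if $\hat S+2MI$ is not positive semidefinite.

\medskip
Let $S$ be the matrix with entries $S_{ij}=\xi_i^\top A(x)\xi_j$ for $i\ne j$, and zero diagonal.

\begin{Claim}\label{clm:sketch}
For any $h$, in each round $\Pr[\|\hat S-S\|_F>1]\le4m^{-8}$.
\end{Claim}

\begin{proof}
Fix $x$, and let $u(\xi,\xi')=\E_z\,h_x(\alpha\xi+\alpha\xi'+\sqrt{1-2\alpha^2}z)$. The norm of its Hermite component of degree $j$ is $(2\alpha^2)^{j/2}$ times that of $h_x$. The signed average over $e,e'$ projects $u$ onto the functions that are odd in both $\xi$ and $\xi'$. The result is $\alpha^2\xi^\top A\xi'$ plus terms of degree at least four, whose total norm is at most $4\alpha^4\cdot3M$. So the bias of $\hat S_{ij}$ has $L^2$ norm at most $12M\alpha^2$. Its sampling error has $L^2$ norm at most $2M\alpha^{-2}m^{-12}$. Hence $\E(\hat S_{ij}-S_{ij})^2\le m^{-10}$, and Markov's inequality finishes the proof.
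\end{proof}

\begin{Lemma}\label{lem:curv}
A polyhedral $h$ passes with probability at least $0.99$. Any $h$ is rejected with probability at least $0.99$ unless
\begin{equation}\label{eq:C}
\big(\E\|(\nabla^2H)_-\|_F^2\big)^{1/2}\le CM^{-87}.
\end{equation}
\end{Lemma}

\begin{proof}
Let $h$ be polyhedral, and define $A^g$ and $S^g$ from $g$ in place of $h$. Convexity gives $A^g\succeq0$. Integration by parts gives
\[
\tr A^g=\bar\sigma\,\E\ip z{\nabla g(\bar\rho x+\bar\sigma z)}\le\bar\sigma M\le1.
\]
So $\xi_i^\top A^g\xi_i$ is at most a convex combination of $\chi^2_1$ variables, and exceeds $M$ with probability at most $\sqrt2e^{-M/4}$. The full matrix $(\xi_i^\top A^g\xi_j)_{i,j}$ is positive semidefinite. Thus $S^g\succeq-MI$ whenever no diagonal entry exceeds $M$. By~\eqref{eq:hg},
\[
\E\|S-S^g\|_F^2\le2(m+1)^2\|h-g\|_2^2\le e^{-M}.
\]
With Claim~\ref{clm:sketch}, a round rejects with probability at most $5m^{-8}$. This proves the first statement.

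Now let $h$ be arbitrary. If a round rejects with probability above $m^{-4}$, we are done. Otherwise, by Claim~\ref{clm:sketch}, $S+LI\succeq0$ except with probability $2m^{-4}$, where $L=3M$. Consider the vector $u$ and the number $X$ given by
\[
u_0=1,\qquad u_j=\xi_j^\top A_-\xi_0/L\quad(1\le j\le m),\qquad X=u^\top(S+LI)u.
\]
Given $x$, for distinct $i,j\ge1$ we have
\[
\E[u_jS_{0j}]=-\frac{\|A_-\|_F^2}L,\qquad\E[u_iu_jS_{ij}]=-\frac{\tr A_-^3}{L^2}\le0,\qquad\E u_j^2=\frac{\|A_-\|_F^2}{L^2}.
\]
Therefore $\E X\le L-(m/L)\,\E\|A_-\|_F^2$.

The $L^8$ norm of a Gaussian bilinear form is at most $C$ times the Frobenius norm of its matrix. Since $|X|\le|u|^2(\|S\|_F+L)$, this gives $\|X\|_2\le Cm^2M$. Now $X\ge0$ except with probability $2m^{-4}$, so $\E X\ge-CM$ by the Cauchy--Schwarz inequality. Comparing the two bounds, $\E\|A_-\|_F^2\le CM^2/m$. The left side of~\eqref{eq:C} is therefore at most $CM/(\sigma^2\sqrt m)=CM^{-87}$.
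\end{proof}

\subsubsection{From curvature to convexity.}

Condition~\eqref{eq:C} allows $H$ to be concave on a set of measure $1/\poly(M)$, which may be far larger than a cell. The next lemma shows that $H$ is nevertheless close to a convex function.

\begin{Lemma}\label{lem:convex}
Let $H$ be smooth with bounded gradient and Hessian, and let $\delta^2=\E\|(\nabla^2H)_-\|_F^2$. Then $\inf\{\|H-\varphi\|_2:\varphi\text{ convex}\}\le2\delta$.
\end{Lemma}

\begin{proof}
We add $H$ repeatedly to a convex function. After each addition we restore strong convexity by adding noise to the law of the gradient. Entropy will bound the total size of these corrections.

Assume $\E H=0$. Let $L>0$ bound the operator norm of $\nabla^2H$, and put $s=16L^2$. Start with $\nu_0=N(0,sI)$. Given $\nu_j$, let $\varphi_j=\varphi_{\nu_j}$, let $\mu_j$ be the law of $\nabla(\varphi_j+H)$, and set
\[
\nu_{j+1}=\mu_j*N(0,sI),\qquad D_{j+1}=\Ent(\mu_j)-\Ent(\nu_{j+1}).
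\]
By Lemma~\ref{lem:caff}, $\nabla^2\varphi_j\succeq4LI$. So $\varphi_j+H$ is strongly convex, and it equals $\varphi_{\mu_j}$.

Put $B_j=(\nabla^2\varphi_j)^{-1}$ and $X_j=B_j^{1/2}(\nabla^2H)B_j^{1/2}$. The operator norm of $X_j$ is at most $1/4$, and $\|X_j\|_F\le L\|B_j\|_F$. By the change of variables formula,
\[
\Ent(\mu_j)-\Ent(\nu_j)=-\E\log\det(I+X_j).
\]
In particular $\Ent(\mu_j)$ is finite. Lemmas~\ref{lem:caff} and~\ref{lem:heat} give $\E\|B_j\|_F^2\le2D_j/s$ for $j\ge1$, and this holds for $j=0$ with $D_0=n/2$. Since $-\log(1+x)\le-x+x^2$ for $|x|\le1/4$,
\begin{align*}
\Ent(\mu_j)-\Ent(\nu_j)&\le\E\tr\big(B_j(\nabla^2H)_-\big)+L^2\,\E\|B_j\|_F^2\\
&\le\delta\sqrt{2D_j/s}+D_j/8\ \le\ \tfrac58D_j+\delta^2/s.
\end{align*}
Summing over $j<N$,
\[
\sum_{j=1}^ND_j\le\Ent(\nu_0)-\Ent(\nu_N)+\frac58\sum_{j=0}^{N-1}D_j+\frac{N\delta^2}s.
\]
Let $N\to\infty$ with $n$ and $H$ fixed. The second moment of $\nu_N$ is $O(N^2)$, so $-\Ent(\nu_N)\le O(\log N)$. It follows that $\frac1N\sum_{j=1}^ND_j\le\frac{8\delta^2}{3s}+o(1)$.

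By Lemmas~\ref{lem:stab} and~\ref{lem:heat}, $\|\varphi_{j+1}-\varphi_j-H\|_2\le\sqrt{sD_{j+1}/2}$. Hence
\[
\Big\|\frac{\varphi_N}N-H\Big\|_2\le\frac{\|\varphi_0\|_2}N+\frac1N\sum_{j=1}^N\sqrt{sD_j/2}\le\sqrt{4/3}\;\delta+o(1),
\]
and $\varphi_N/N$ is convex.
\end{proof}

\subsection{Counting test}\label{sec:count}

For any $h$, define
\[
p(x)=\gamma\{y:d(x,y)\le\tau\},\qquad\cA=\{x:d(x,\bot)>\tau\},\qquad Q=\int_{\cA}\frac{d\gamma(x)}{\max(p(x),p_0)}.
\]
The number $Q$ is our proxy for the number of nonzero slopes of $h$. To estimate $p(x)$ from below, we use the gap between $h$ and its tangent at $x$. Let $U_x(y)$ be
\[
h(y)-h(x)-e^{2M}\big(h(x+e^{-2M}(y-x))-h(x)\big),
\]
truncated to the interval $[0,4M]$. For $0\le b\le\beta$, let $\tilde\pi_b$ be the probability measure proportional to $e^{-bU_x}\gamma$.

Put $\omega=1/(2\beta M)$, and let $K_b$ be the following Metropolis kernel, a lazy version of the one in~\cite{CRSW13}. From $y$, stay put with probability $1/2$. Otherwise propose
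\begin{equation}\label{eq:prop}
y'=(1-\omega^2)y+\sqrt{1-(1-\omega^2)^2}\;z,
\end{equation}
and move there with probability $\min(1,e^{bU_x(y)-bU_x(y')})$. This kernel is reversible with respect to $\tilde\pi_b$, whatever $h$ is. Let $\Delta=M^{-31}$, $J=\beta/\Delta$ and $T=M^2/\omega^2$.

A \emph{run at $x$} draws $y_0\sim\gamma$, and obtains $y_j$ from $y_{j-1}$ by $T$ steps of $K_{j\Delta}$, for $j=1,\dots,J$. It returns
\[
W\cdot\one[\hat d(x,y_J)\le3\tau/4],\qquad\text{where }W=\exp\Big(-\Delta\sum_{j=0}^{J-1}U_x(y_j)\Big).
\]
Let $\hat p(x)$ be the \emph{minimum} value returned by $M^3$ independent runs. (Minima of unbiased estimates are used in the same way for model counting in~\cite{GHSS07}.) Put
\[
Y=\frac{\one[\hat d(x,\bot)>3\tau/4]}{\max(\hat p(x),p_0)},\qquad x\sim\gamma.
\]

\noindent{\tt Counting Test:} Reject if the average of $M^{43}$ independent copies of $Y$ exceeds $(1+4/M)k$.

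\begin{Lemma}\label{lem:count}
A polyhedral $h$ passes with probability at least $0.99$. Any $h$ is rejected with probability at least $0.99$ unless
\begin{equation}\label{eq:N}
Q\le(1+9/M)k.
\end{equation}
\end{Lemma}

The proof has four steps.
\begin{enumerate}
\item For any $h$, the estimate $\hat p(x)$ is unlikely to exceed $p(x)$ by much.
\item For polyhedral $h$, most points lie well inside their cells.
\item At such points the kernels $K_b$ mix at a rate that does not depend on $n$.
\item As a result, $\hat p(x)$ is nearly as large as the measure of the cell of $x$.
\end{enumerate}

\paragraph{Step 1:}
Weight the law of $y_j$ by $\exp(-\Delta\sum_{i<j}U_x(y_i))$. By induction on $j$, the result is the measure $e^{-j\Delta U_x}\gamma$, because $K_{j\Delta}$ preserves that measure. So for every bounded function $u$,
\begin{equation}\label{eq:ais}
\E[W\,u(y_J)]=\int e^{-\beta U_x}u\,d\gamma.
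\end{equation}

\begin{Claim}\label{clm:sound}
For any $h$, we have $\E Y\ge(1-3/M)Q$.
\end{Claim}

\begin{proof}
Fix $x\in\cA$. By~\eqref{eq:dhat}, \eqref{eq:ais} and $U_x\ge0$, a run has expected value at most $p(x)+e^{-M^2}$. By Markov's inequality, except with probability $(1+1/M)^{-M^3}$,
\[
\hat p(x)\le(1+1/M)(p(x)+e^{-M^2})\le(1+2/M)\max(p(x),p_0).
\]
The numerator of $Y$ equals $1$ except with probability $e^{-M^2}$. Integrating over $\cA$ proves the claim.
\end{proof}

\paragraph{Step 2:}
In Steps 2--4, $h$ is polyhedral. The \emph{cells} $R_i=\{g=\ell_i\}$ are convex and overlap only in null sets. Let $i(x)$ be the least $i$ with $x\in R_i$. Different facets may be almost parallel, so we separate a cell only from those with a clearly different slope. Define
\[
\Gamma_i(y)=\max\{\ell_j(y)-\ell_i(y):|w_j-w_i|>\tau/5\},\qquad E_i=R_i\cap\{\Gamma_i\le-\zeta\},
\]
with $\max\emptyset=-\infty$. Both $\Gamma_i$ and $E_i$ are convex.

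\begin{Claim}\label{clm:flat}
If $y\in G$ and $\Gamma_i(y)<-4\sigma M$, then $\|F_y-\ip{w_i}\cdot\|_2\le\tau/4$.
\end{Claim}

\begin{proof}
Let $g_i=\max\{\ell_j:|w_j-w_i|\le\tau/5\}$. For $z\in G$, passing from $y$ to $\rho y+\sigma z$ changes each $\ell_j-\ell_i$ by at most $2M(1-\rho+\sigma)\le4\sigma M$. So $g=g_i$ at $\rho y+\sigma z$. As in~\eqref{eq:hg}, this gives $\|(h-g_i)(\rho y+\sigma\,\cdot)\|_2\le2e^{-10M}$. The function $g_i-\ell_i$ is $\tau/5$-Lipschitz. By the Poincar\'e inequality, the norm in the claim is at most $\tau/5+2e^{-10M}/\sigma$.
\end{proof}

Call $x$ \emph{good} if, with $i=i(x)$,
\[
x\in G\cap E_i,\qquad\gamma(E_i)\ge e^{-M},\qquad\ell_i(x)-\ell_j(x)\ge e^{-M}|w_i-w_j|\ \text{ for all }j.
\]

\begin{Claim}\label{clm:good}
A random point is good except with probability $CM^{-23}$.
\end{Claim}

\begin{proof}
The sets $E_i$ of measure below $e^{-M}$ have total measure at most $(k+1)e^{-M}$. The last condition fails with probability at most $(k+1)^2e^{-M}$, by a union bound over pairs. It remains to bound the probability $q$ that $x\in G$ and $\Gamma_{i(x)}(x)>-\zeta$.

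Let $r=20\zeta/\tau$, $x'=\sqrt{1-r^2}\,x+rz$ and $X=g(x')-\ell_{i(x)}(x')\ge0$. Since $x'\sim\gamma$,
\[
\E X=(1-\sqrt{1-r^2})\,\E\ip{w_{i(x)}}x\le r^2M.
\]
On the event in question, write $i=i(x)$ and let $j$ attain $\Gamma_i(x)$. Then
\[
X\ge\ell_j(x')-\ell_i(x')\ge-\zeta-2Mr^2+r\ip{w_j-w_i}z .
\]
With probability at least $1/7$ over $z$, the last term is at least $r\tau/5=4\zeta$, and then $X\ge2\zeta$. So $q\le7r^2M/(2\zeta)=1400M^{-23}$.
\end{proof}

\paragraph{Step 3:}
Fix a good $x$, and put $i=i(x)$ and $V=g-\ell_i$. The function $V$ is convex, nonnegative and $2$-Lipschitz, and it vanishes on $R_i$.

Let $y\in G$. Then $|\ip{w_j-w_i}{y-x}|\le2M|w_j-w_i|$ for all $j$. Hence $V(y)\le4M$, and the point $x+e^{-2M}(y-x)$ lies in $G\cap R_i$. So the expression defining $U_x(y)$ would equal $V(y)$ with $g$ in place of $h$, and $|U_x(y)-V(y)|\le e^{-7M}$. For $0\le b\le\beta$ this gives
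\begin{equation}\label{eq:UV}
\|e^{-bU_x}-e^{-bV}\|_1\le e^{-6M},\qquad\int e^{-bV}d\gamma\ge\gamma(R_i)\ge e^{-M}.
\end{equation}
Let $\pi_b$ be the probability measure proportional to $e^{-bV}\gamma$. Write $r$ and $\tilde r$ for the densities of $\pi_b$ and $\tilde\pi_b$ with respect to $\gamma$. By~\eqref{eq:UV},
\begin{equation}\label{eq:rr}
\|r-\tilde r\|_1\le2e^{-5M}.
\end{equation}
With $y\sim\gamma$ and $y'$ as in~\eqref{eq:prop}, define
\[
\cE_r(u)=\tfrac12\E\big[(u(y)-u(y'))^2\min(r(y),r(y'))\big].
\]

\begin{Claim}\label{clm:poinc}
Every $u:\R^n\to[0,2]$ satisfies $\Var_{\tilde\pi_b}u\le C\omega^{-2}\big(\cE_{\tilde r}(u)+e^{-5M}\big)$.
\end{Claim}

\begin{proof}
By~\eqref{eq:rr}, it is enough to prove this for $\pi_b$ and $r$. We compare with the proximal sampler~\cite{LST21,CCSW22}.

Let $\gamma_w=N(\sqrt{1-\omega^2}\,w,\omega^2I)$. If $w\sim\gamma$, two independent samples from $\gamma_w$ have the law of the pair $(y,y')$ in the definition of $\cE_r$. Now draw $y\sim\pi_b$ and let $w=\sqrt{1-\omega^2}\,y+\omega z$. Then $w$ has density $\bar r(w)=\int r\,d\gamma_w$ with respect to $\gamma$. Given $w$, the point $y$ has density $r_w=r/\bar r(w)$ with respect to $\gamma_w$.

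The law of $w$ is a $1$-Lipschitz image of the $1$-strongly log-concave measure $\pi_b\otimes\gamma$, so it has Poincar\'e constant at most $1$. The conditional law of $y$ has covariance at most $\omega^2I$. Hence
\[
\big|\nabla_w\E[u(y)\mid w]\big|^2=\frac{1-\omega^2}{\omega^4}\,\big|\Cov(u(y),y\mid w)\big|^2\le\omega^{-2}\Var(u(y)\mid w).
\]
The law of total variance now gives $\Var_{\pi_b}u\le2\omega^{-2}\,\E\Var(u(y)\mid w)$.

Next, separating the pairs at which $r_w$ exceeds $e$,
\begin{align*}
\Var(u(y)\mid w)&=\frac12\iint(u(y)-u(y'))^2\,r_w(y)r_w(y')\,d\gamma_w\,d\gamma_w\\
&\le\frac e2\iint(u(y)-u(y'))^2\min(r_w(y),r_w(y'))\,d\gamma_w\,d\gamma_w+4\int_{r_w>e}r_w\,d\gamma_w .
\end{align*}
The first term averages over $w$ to $e\,\cE_r(u)$. For the second, view $\log r_w$ as a function of the standard Gaussian vector underlying $\gamma_w$. Its Lipschitz constant is at most $2\beta\omega=1/M$, and its mean is at most $0$ by Jensen's inequality. Therefore
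\[
\int_{r_w>e}r_w\,d\gamma_w\le e^{1-M^2}\int r_w^{M^2}d\gamma_w\le e^{1-M^2/2}.\qedhere
\]
\end{proof}

\begin{Claim}\label{clm:mix}
The law of each $y_j$ is within total variation distance $Je^{-2M}$ of $\tilde\pi_{j\Delta}$.
\end{Claim}

\begin{proof}
Let $b=j\Delta$ with $j\ge1$. The kernel $K_b$ is reversible and lazy, with Dirichlet form $\frac12\cE_{\tilde r}$. So for $u$ with values in $[0,2]$, Claim~\ref{clm:poinc} gives
\[
\Var_{\tilde\pi_b}(K_bu)\le\Var_{\tilde\pi_b}u-\tfrac12\cE_{\tilde r}(u)\le(1-\omega^2/C)\Var_{\tilde\pi_b}u+e^{-5M}.
\]
Take $u=d\tilde\pi_{b-\Delta}/d\tilde\pi_b$, which is at most $e^{4M\Delta}\le2$. Iterating $T$ times gives $\Var_{\tilde\pi_b}(K_b^Tu)\le e^{-4M}$. Thus $T$ steps take $\tilde\pi_{b-\Delta}$ to within $e^{-2M}$ of $\tilde\pi_b$. These errors add over the stages, and $y_0\sim\tilde\pi_0$.
\end{proof}

\paragraph{Step 4:}
We show that the weight $W$ is large and that the run ends where $h$ has the right slope.

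\begin{Claim}\label{clm:run}
If $x$ is good, a run at $x$ returns at least $(1-2/M)\gamma(R_i)$, except with probability $CM^{-27}$.
\end{Claim}

\begin{proof}
Let $Z=\int e^{-\beta U_x}d\gamma$, so that $\E W=Z$ by~\eqref{eq:ais}. The function $v(b)=\int U_x\,d\tilde\pi_b$ is non-increasing with values in $[0,4M]$, and $\log Z=-\int_0^\beta v(b)\,db$. By Claim~\ref{clm:mix},
\[
\E\log W\ge-\Delta\sum_{j<J}v(j\Delta)-4M\beta Je^{-2M}\ge\log Z-5M\Delta .
\]
So the nonnegative variable $W/Z-1-\log(W/Z)$ has mean at most $5M^{-30}$. It is at least $1/(2M^2)$ when $W<(1-1/M)Z$, so that event has probability at most $10M^{-28}$. Outside it, $W\ge(1-2/M)\gamma(R_i)$ by~\eqref{eq:UV}.

We turn to the endpoint $y_J$. Let $E'=\{V\le3M/\beta\}$. By~\eqref{eq:UV}, $\pi_\beta(E')\ge1-e^{-2M}$. Since $V\ge0$ vanishes on $E_i$, we also have $\pi_\beta(E_i)\ge\gamma(E_i)\ge e^{-M}$. With $\kappa=M^{-28}$, log-concavity gives
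\[
\pi_\beta\big((1-\kappa)E'+\kappa E_i\big)\ge(1-e^{-2M})e^{-\kappa M}\ge1-2M^{-27}.
\]
The function $\Gamma_i$ is convex and at most $V$. On this set, therefore,
\[
\Gamma_i\le3M/\beta-\kappa\zeta=3M^{-75}-M^{-74}<-4\sigma M.
\]
Moreover $\pi_\beta(G^c)\le e^{M-M^2/3}$. By~\eqref{eq:rr} and Claim~\ref{clm:mix}, the point $y_J$ satisfies the hypothesis of Claim~\ref{clm:flat} except with probability $3M^{-27}$. The point $x$ satisfies it too, and then $d(x,y_J)\le\tau/2$. By~\eqref{eq:dhat}, the run then returns $W$ except with probability $e^{-M^2}$.
\end{proof}

\subsubsection{Finishing the counting test.}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
We have $0\le Y\le kM^{20}$. By Chebyshev's inequality, the average in the test is within $k/M$ of $\E Y$ except with probability $1/M$.

Let $h$ be polyhedral and let $x$ be good. If $i(x)=0$, then $d(x,\bot)\le\tau/4$ by Claim~\ref{clm:flat}, so $Y=0$ except with probability $e^{-M^2}$. If $i(x)=i\ge1$, then Claim~\ref{clm:run} gives $Y\le1/((1-2/M)\gamma(R_i))$ except with probability $CM^{-24}$. There are at most $k$ such cells. With Claim~\ref{clm:good},
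\[
\E Y\le\frac k{1-2/M}+CM^{-23}\cdot kM^{20}\le(1+3/M)k,
\]
and the test passes. On the other hand, if~\eqref{eq:N} fails, then $\E Y>(1+5/M)k$ by Claim~\ref{clm:sound}, and the test rejects.
\end{proof}

A bound on $Q$ yields a short list of slopes.

\begin{Lemma}\label{lem:cover}
Suppose~\eqref{eq:N} holds. Then there are points $x_1,\dots,x_{k'}$, with $k'\le(1+11/M)k$, such that every $x$ outside a set of measure at most $2M^{-20}$ is within $d$-distance $3M^{-9}$ of $\{\bot,x_1,\dots,x_{k'}\}$.
\end{Lemma}

\begin{proof}
Call $x$ a \emph{peak} if $p(x)\ge p_0$ and $p(y)\le(1+1/M)p(x)$ whenever $d(x,y)\le\tau$. From a point with $p(x)\ge p_0$ that is not a peak, we can move a distance at most $\tau$ and multiply $p$ by more than $1+1/M$. Since $p\le1$ and $\log(1/p_0)\le M$, we reach a peak within $2M^2$ moves.

Consider a family of peaks at distance more than $2\tau$ from each other and from $\bot$. Their balls of radius $\tau$ are disjoint and lie in $\cA$. By the definition of a peak, each ball contributes at least $1/(1+1/M)$ to $Q$. So the family has at most $(1+1/M)Q\le(1+11/M)k$ members. Take a maximal such family. Every $x$ with $p(x)\ge p_0$ is then within $(2M^2+2)\tau\le3M^{-9}$ of a member or of $\bot$, and so is every $x\notin\cA$. The remaining points have measure at most $p_0Q\le2M^{-20}$.
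\end{proof}

\subsection{Correctness and query complexity}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Each test uses $\poly(M)$ values of $h$ and $\poly(M)$ operations on numbers and on vectors in $\R^n$. This gives the stated query and time bounds. If $f\in\cH_k$, then by Lemmas~\ref{lem:gauge}, \ref{lem:slope}, \ref{lem:curv} and~\ref{lem:count} the algorithm accepts with probability at least $0.96$.

Suppose that $\dist(f,\cH_k)>\eps$. Then $\gamma\{f=1\}>\eps$, so line 1 finds a point $x_0$ with probability at least $0.99$. Fix $x_0$, and hence $h$. If~\eqref{eq:margin} fails on a set of measure above $\eps/4$, the {\tt Margin Test} rejects with probability at least $0.99$. If one of~\eqref{eq:S}, \eqref{eq:C} and~\eqref{eq:N} fails, the corresponding test rejects with probability at least $0.99$. We assume that none of these four failures occurs, and derive a contradiction.

\medskip\noindent\emph{A convex approximation.}
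By~\eqref{eq:C} and Lemma~\ref{lem:convex}, some convex $\varphi$ has $\|H-\varphi\|_2\le CM^{-87}$. The function $\bar\varphi=P_{t/2}\varphi$ is convex, and $P_th=P_{t/2}H$. By~\eqref{eq:ou} and $t\ge\sigma^2/2$,
\[
\|\bar\varphi-P_th\|_2\le CM^{-87},\qquad\|\nabla\bar\varphi-\nabla P_th\|_2\le CM^{-11}.
\]
By~\eqref{eq:grad} and~\eqref{eq:S}, the points with $d(x,\bot)>3$ contribute at most $9M^2\sigma$ to $\E\,d(x,\bot)^2$. So~\eqref{eq:ou} also gives
\[
\|h-P_th\|_2^2\le\sigma^2\,\E\,d(x,\bot)^2\le10\sigma^2.
\]

\noindent\emph{Rounding the gradient.}
Take the points of Lemma~\ref{lem:cover}. Let $q(x)=\nabla P_th(x_j)$ for the first $j$ with $d(x,x_j)\le3M^{-9}$, and let $q(x)=0$ if there is none. By~\eqref{eq:grad},
\[
\|\nabla P_th-q\|_2^2\le9M^{-18}+9\cdot2M^{-20}+9M^2\sigma\le10M^{-18}.
\]
Let $\nu$ be the law of $q$, and put $\psi=\varphi_\nu+\E\bar\varphi$. The function $\bar\varphi-\E\bar\varphi$ is the Brenier potential of the law of $\nabla\bar\varphi$. So Lemma~\ref{lem:stab} gives $\|\bar\varphi-\psi\|_2\le\|\nabla\bar\varphi-q\|_2$. Altogether,
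\[
\|h-\psi\|_2\le M^{-8}.
\]

\noindent\emph{Back to sets.}
The function $\psi$ is convex, and almost everywhere its gradient is $0$ or one of at most $k'$ other vectors. It is the supremum of its tangents at these points, and tangents with equal slopes coincide. Hence $K'=\{\psi\le\theta\}$ is empty or an intersection of at most $k'$ halfspaces. Wherever~\eqref{eq:margin} holds and $|h-\psi|<\eta$, we have $f=\one_{K'}$. Therefore
\[
\dist(f,\one_{K'})\le\eps/4+M^{-16}/\eta^2=\eps/4+M^{-2}.
\]
If $K'$ uses more than $k$ halfspaces, assign each point outside $K'$ to the first halfspace that excludes it. Keep the $k$ halfspaces with the largest assigned measure. This enlarges $K'$ by measure at most $(k'-k)/k'\le11/M$. So $\dist(f,\cH_k)\le\eps/4+12/M<\eps$, a contradiction.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

We prove the two parts of Theorem~\ref{thm:lower} in turn.

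\medskip\noindent\textbf{Proof of Item (a):}
Let $f$ be the indicator of the closed ball of radius $\sqrt n$. A member of $\cH_k$ depends only on the projection of $x$ onto some $k$-dimensional subspace. By the central limit theorem, the probability of the ball given this projection tends to $1/2$ in $L^1$ as $n\to\infty$. By rotation invariance, the rate does not depend on the subspace. So $\dist(f,\cH_k)>1/3$ for large $n$.

Suppose a tester with one-sided error makes at most $k$ queries. Countably many members of $\cH_k$ have rational coefficients, so for almost every random seed the tester accepts all of them. Fix such a seed and run the tester on $f$. Each query outside the ball is separated from the ball by a rational halfspace. The intersection of these halfspaces gives the same answers as $f$. So the tester accepts $f$ with probability $1$, a contradiction.\qed

\medskip\noindent\textbf{Proof of Item (b):}
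We use the following theorem of~\cite{CDNSW24}: for some constant $\eps_0>0$ and all large $n$, every non-adaptive algorithm for {\sc ConvexityTesting} with distance $\eps_0$ makes at least $n^{0.24}$ queries.

Let $\eps=\eps_0/2$, and let $n$ be the largest integer with $(3n^7)^n\le k$. Then $n=\Theta(\log k/\log\log k)$. Take a non-adaptive algorithm for {\sc PolytopeTesting} with $q\le n$ queries, and repeat it $O(1)$ times to reduce its error to $1/10$. To test a set $S$ for convexity, draw $z\sim\gamma$ and run this algorithm on $(S\cap B)+z/n^2$, where $B$ is the ball of radius $n$.

With high probability, the truncation and the translation change Gaussian measures by $o(1)$. So if $S$ is $\eps_0$-far from convex, the new set is more than $\eps$-far from $\cH_k$, and it is rejected.

Now let $S$ be convex, and assume that $K=S\cap B$ is nonempty. Take an $n^{-7}$-net of the unit sphere with at most $k$ points. Let $K'$ be the intersection of the supporting halfspaces of $K$ with these normals. Then $K\subseteq K'\subseteq2B$, and every point of $K'$ is within distance $3n^{-6}$ of $K$. A fixed query distinguishes $K+z/n^2$ from $K'+z/n^2$ only if $z$ lies outside a fixed convex set and within distance $3n^{-4}$ of it. By Ball's bound on the Gaussian surface area of convex sets~\cite{Ball93}, this has probability $O(n^{1/4}\cdot n^{-4})$. By a union bound over the queries, the algorithm accepts with probability at least $9/10-o(1)$.

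Hence $q=\Omega(n^{0.24})=\Omega(\log^{1/5}k)$. An adaptive algorithm with $q$ queries can be simulated by a non-adaptive one with $2^q$ queries, which gives the bound $\Omega(\log\log k)$.\qed

\end{document}
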